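\documentclass[10pt,a4paper,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{thmint}{Theorem}
\renewcommand{\thethmint}{\Alph{thmint}}
\newtheorem{corint}[thmint]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\bR}{\mathbb R}
\newcommand{\fG}{\mathsf G}\newcommand{\fH}{\mathsf H}\newcommand{\fK}{\mathsf K}
\newcommand{\fL}{\mathsf L}\newcommand{\fT}{\mathsf T}
\renewcommand{\gg}{\mathfrak g}
\newcommand{\ga}{\mathfrak a}\newcommand{\gb}{\mathfrak b}\newcommand{\gh}{\mathfrak h}
\newcommand{\gl}{\mathfrak l}\newcommand{\gm}{\mathfrak m}\newcommand{\gn}{\mathfrak n}
\newcommand{\gs}{\mathfrak s}\newcommand{\gt}{\mathfrak t}\newcommand{\gu}{\mathfrak u}
\newcommand{\cA}{\mathcal A}\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
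\newcommand{\cG}{\mathcal G}\newcommand{\cP}{\mathcal P}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\scal}{scal}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\dive}{div}

\title{The structure of ancient homogeneous Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify ancient homogeneous Ricci flows in terms of locally homogeneous Einstein metrics. Every such flow is the product of a compact one and a Euclidean space. A compact one has a unique collapsing torus, is invariant under it, and converges after rescaling to an Einstein metric on the local base. Every torus and every Einstein metric on its base occur, and we determine the space of solutions with a given limit.
\end{abstract}

\maketitle

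\section{Introduction}

A solution to the Ricci flow $\partial_tg=-2\Ric(g)$ on a connected manifold $M$ is \emph{ancient} if it exists on a half-line $(-\infty,t_0]$, and \emph{homogeneous} if it is invariant under a transitive Lie group. B\"ohm, Lafuente and Simon \cite{BLS} showed that such solutions are of Type I. They also showed that, for compact $M$, the non-collapsed ones come out of an Einstein metric on $M$. A solution is \emph{collapsed} if the injectivity radius of $g(t)/|t|$ has no positive lower bound as $t\to-\infty$.

Collapsed examples on torus bundles were found in \cite{BKN,LW}, among other places. Pediconi and Sbiti \cite[Theorem A]{PS} then constructed a family of them for every invariant Einstein metric on the base of a homogeneous bundle whose fiber is a \emph{maximal} torus of the gauge group. They expected all collapsed ancient solutions to be of submersion type. We remove the maximality assumption, confirm this expectation, and account for all ancient solutions.

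\smallskip
Let $M=\fG/\fH$ be connected, almost effective and not a torus, with $\fG$ and $\fH$ compact but possibly disconnected. Fix an $\Ad(\fG)$-invariant inner product $Q$ on $\gg$, and put $\gm=\gh^\perp$ and $\gm_0=\{X\in\gm:[\gh,X]=0\}$. For an $\Ad(\fH)$-invariant abelian subalgebra $\gt\subset\gm_0$, possibly zero, write
\[
\fT=\exp\gt,\qquad \fK=\fH\fT,\qquad \gm=\gt+\gn\quad(Q\text{-orthogonally}).
\]
We do not require $\fK$ to be closed, so $N=\fG/\fK$ is in general only a locally homogeneous space. Its invariant metrics are the $\Ad(\fK)$-invariant inner products on $\gn$. We call $(\gt,\bar g)$ an \emph{Einstein pair} if $\bar g$ is such a metric and $\Ric_N(\bar g)=\frac12\bar g$.

\begin{thmint}\label{A}
For every ancient $\fG$-invariant Ricci flow $g(t)$ on $M$ there is a unique Einstein pair $(\gt,\bar g)$ such that $g(t)/|t|\to0\oplus\bar g$ on $\gm$ as $t\to-\infty$. Moreover:
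\begin{itemize}
\item[a)] $g(t)$ is $\Ad(\fK)$-invariant for all $t$, so $M\to N$ is a local Riemannian submersion with flat, totally geodesic fibers;
\item[b)] without any rescaling, $g(t)|_\gt$ converges to an inner product $h_\infty$, and the horizontal space converges;
\item[c)] $(M,g(t)/|t|)$ converges in the Gromov--Hausdorff topology to $\fG/\overline{\fK}$ with the quotient metric of $\bar g$, and $g(t)$ is collapsed if and only if $\gt\ne0$.
\end{itemize}
\end{thmint}

Let $\cA_M(\gt,\bar g)$ be the space of maximally extended ancient solutions with limit $0\oplus\bar g$. Let $\cA_N(\bar g)$ be the space of those on $N$ with limit $\bar g$; it is the stable set of $\bar g$ for a finite-dimensional gradient flow. The topologies are specified in Section \ref{sec:B}. Put $\nu=\dim\Sym(\gt)^{\Ad(\fH)}$, which equals $\frac{d(d+1)}2$ if $\fH$ is connected and $d=\dim\gt$. Let $q$ be the coindex of $\bar g$ as a critical point of the scalar curvature on invariant metrics of fixed volume form. We call $\bar g$ \emph{non-degenerate} if this critical point satisfies the Morse--Bott condition.

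\begin{thmint}\label{B}
For every Einstein pair there is a homeomorphism
\[
\cA_M(\gt,\bar g)\simeq\Sym_+(\gt)^{\Ad(\fH)}\times\cA_N(\bar g)
\]
whose first component is $h_\infty$. In particular, $\cA_M(\gt,\bar g)$ contains a copy of $\bR^{\nu+q+1}$, and is homeomorphic to $\bR^{\nu+q+1}$ if $\bar g$ is non-degenerate.
\end{thmint}

For $\gt\neq0$, time translations and parabolic rescalings account for two parameters, which leaves $\nu+q-1$. Thus the existence theorem of \cite{PS} holds for every torus, and its parameter count is exact in the non-degenerate case. It is also left open in \cite{PS} whether the solutions found there are isometric to each other. We show that each isometry class contains at most countably many of them (Proposition \ref{iso}).

The restriction to compact manifolds turns out to be harmless.

\begin{thmint}\label{C}
Every ancient homogeneous Ricci flow is the Riemannian product of an ancient homogeneous Ricci flow on a compact manifold and a Euclidean space.
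\end{thmint}

Non-closed tori cannot be avoided, as the following example shows.

\begin{corint}\label{D}
There are left-invariant ancient solutions on $\mathsf{SU}(2)\times\mathsf{SU}(2)$ for which $g(t)/|t|$ converges in the Gromov--Hausdorff topology to a non-Einstein metric on $S^2\times S^2$.
\end{corint}

The closest earlier results are those of Krishnan, Pediconi and Sbiti \cite{KPS}. They prove toral symmetry assuming that the collapsing torus is unique and that the solution is diagonal for a special kind of decomposition. They prove convergence assuming toral symmetry and a rigidity condition on the torus, which holds if it is unique and maximal. Theorem \ref{A} needs none of these hypotheses. The preprint \cite{KP} of Krishnan and Pediconi asserts that, on a compact manifold, some blow-down sequence converges locally to a shrinking soliton, and it records the non-compact case as open. We do not use its results; see the end of Section \ref{sec:D}. For non-collapsed solutions with a compact tangent shrinker, parametrizations without symmetry assumptions are given in \cite{Li} and the references there.

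\smallskip
The proof of Theorem \ref{A} starts from a quantitative form of Pediconi's description \cite{Ped} of invariant metrics with bounded curvature. It yields a lower bound for a monotone quantity, and this singles out $\gt$. We then show that almost Killing fields near $\gt$ improve faster than any power of $|t|$ under a heat flow constrained to an adjoint orbit. Theorem \ref{B} follows by comparing the flows on $M$ and on $N$. For Theorem \ref{C} we use Poincar\'e recurrence among blow-down limits.

Section \ref{sec:prel} fixes notation and Section \ref{sec:tools} contains the two basic estimates. Sections \ref{sec:A}--\ref{sec:D} prove the four statements above, in order.

\section{Preliminaries on homogeneous spaces}\label{sec:prel}

\subsection{Ancient solutions and invariant tensors}
Let $m=\dim M$. We translate time so that the solution exists on $(-\infty,-1]$, and write $\tau=-t$, $s=\log\tau$ and $g_\tau=g(-\tau)$. By \cite[Corollary 2]{BLS} and Shi's estimates, every ancient homogeneous solution, compact or not, satisfies
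\begin{equation}\label{typeI}
|\nabla^k\Rm(g_\tau)|\le C_k\tau^{-1-k/2}\qquad(\tau\ge1,\ k\ge0).
\end{equation}
Norms refer to the current metric unless a subscript says otherwise. The symbol $\tau^{o(1)}$ denotes a positive function whose logarithm is $o(\log\tau)$.

If the transitive Lie algebra is unimodular, invariant vector fields are divergence free. Integration by parts then holds pointwise for invariant tensors, and for equivariant tensors with values in an orthogonal representation. This remains true on locally homogeneous spaces. For an invariant vector field $X$, or a divergence free equivariant one, the Bochner formulas become
\begin{equation}\label{bochner}
|\nabla X|^2=\tfrac12|\cL_Xg|^2+\Ric(X,X),\qquad |dX^\flat|^2=|\nabla X|^2+\Ric(X,X)\ge2\Ric(X,X).
\end{equation}

On the finite cover $\fG^{\rm o}/\fH^{\rm o}$ of a compact $M$, the invariant vector fields are the elements $X\in\gm_0$, and $\cL_X$ acts on invariant tensors through $\ad X|_\gm$. Computations with these fields are made on that cover.

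We use the {\L}ojasiewicz inequality \cite{Loj} in the following form. If a real analytic function $f$ vanishes on a compact set, then $|f|^{1-\alpha}\le C|\nabla f|$ near that set for some $\alpha\in(0,\frac12]$.

\subsection{Homogeneous torus bundles}
An $\Ad(\fK)$-invariant inner product on $\gm$ can be written uniquely as
\[
g=h(\vartheta,\vartheta)+b,\qquad \vartheta=\mathrm{pr}_\gt+A,
\]
where $h$ and $b$ are invariant inner products on $\gt$ and $\gn$, and $A:\gn\to\gt$ is equivariant. Unlike in \cite{PS}, where maximality forces $A=0$, the connection may vary. Its curvature is $F=d\vartheta=F_0+dA$. By O'Neill's formulas \cite[9.36]{Bes}, the Ricci flow reads (see also \cite{Lott})
\begin{equation}\label{KK}
\partial_\tau h=\langle hF,hF\rangle_b,\qquad \partial_\tau A=\delta_bF,\qquad \partial_\tau b=2\Ric_N(b)-F^2_{h,b}.
\end{equation}
Here $F^2_{h,b}(X,X)=\sum_i|F(X,v_i)|_h^2$ for a $b$-orthonormal basis $(v_i)$. With $\beta=b/\tau$ and $'=\partial_s$, this becomes
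\begin{equation}\label{KKs}
h'=e^{-s}\langle hF,hF\rangle_\beta,\qquad A'=\delta_\beta(F_0+dA),\qquad \beta'=-\nabla\Phi(\beta)-e^{-s}F^2_{h,\beta},
\end{equation}
where $\Phi(\beta)=2\scal_N(\beta)+\log\det\beta$ has gradient $\beta-2\Ric_N(\beta)$.

\begin{lemma}\label{conn}
Let $(\gt,\bar g)$ be an Einstein pair and let $\beta(s)\to\bar g$. Then non-zero invariant $1$-forms solving $\alpha'=\delta_\beta d\alpha$ grow at least like $e^{s/2}$. The second equation in \eqref{KKs} has exactly one solution that is $o(e^{s/2})$, and it converges to $\bar A=-(\delta_{\bar g}d)^{-1}\delta_{\bar g}F_0$.
\end{lemma}

\begin{proof}
By \eqref{bochner}, $\delta_{\bar g}d\ge1$. So the propagator of the homogeneous equation satisfies $\|U(s,r)\|_{\bar g}\le e^{-(r-s)/2}$ for $r\ge s\gg0$. This gives the growth and the uniqueness. The solution is $\bar A-\int_s^\infty U(s,r)\,\delta_{\beta(r)}(F_0+d\bar A)\,dr$.
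\end{proof}

\section{Curvature estimates and monotonicity}\label{sec:tools}

\subsection{The Ricci curvature of short directions}
Let $g$ be an invariant metric on a compact $\fG/\fH$, with eigenvalues $x_1\le\dots\le x_m$ relative to $Q$. Choose a $Q$-orthonormal eigenbasis $(e_i)$ with each $e_i$ in $\gm_0$ or orthogonal to it.

\begin{prop}\label{alg}
There are $C>0$ and $\theta\in(0,1]$, depending only on $(\fG,\fH,Q)$, such that if $\sec(g)\le\kappa$ with $\kappa>0$, then:
\begin{itemize}
\item[i)] $|[e_i,e_j]|_Q^2\le C\kappa x_j$ for $i\le j$, and $e_i\in\gm_0$ whenever $C\kappa x_i<1$;
\item[ii)] $|\cL_{e_i}g|^2\le C\kappa x_i^2/x_1$ whenever $e_i\in\gm_0$;
\item[iii)] $\sum_{i\le l}\Ric(e_i,e_i)/x_i\le C\kappa(\kappa x_l)^\theta$ for every $l$.
\end{itemize}
\end{prop}

\begin{proof}
Put $c_{ijk}=Q([e_i,e_j],e_k)$. Note that $[e_i,e_j]_\gh=0$ unless $x_i=x_j$. By \cite[7.30]{Bes},
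\[
\sec(e_i,e_j)=\frac{|[e_i,e_j]_\gh|_Q^2}{x_i}+\sum_k\sigma_{ij}^k,\qquad
\sigma_{ij}^k=c_{ijk}^2\,\frac{(x_i-x_j)^2+2x_k(x_i+x_j)-3x_k^2}{4x_ix_jx_k}.
\]
For a triple $i<j<k$ write $(a,b,c)=(x_i,x_j,x_k)$, $\gamma=c_{ijk}^2$ and $w=\gamma/(4abc)$. Then
\begin{align*}
\sigma_{jk}^i&=w\big((c-b)^2+2a(b+c)-3a^2\big)\ge wac,\\
\sigma_{ik}^j&=w\big(a^2+(c-b)(c+3b-2a)\big)\ge wc(c-b),\\
\sigma_{ij}^k&=w\big(a^2-(c-b)(3c+b-2a)\big)\ge-3\sigma_{ik}^j.
\end{align*}
So the triple contributes at least $\sigma_{jk}^i+\sigma_{ik}^j\geq 0$ to $\sum_{i<j}4^j\sec(e_i,e_j)\le C\kappa$. Hence
\begin{equation}\label{triple}
|[e_i,e_j]_\gh|_Q^2\le C\kappa x_i,\qquad \gamma\le C\kappa b,\qquad \gamma(c-b)\le C\kappa ab.
\end{equation}
The number $\sum_j|[e_i,e_j]_\gh|_Q^2$ vanishes if $e_i\in\gm_0$ and has a uniform positive lower bound otherwise. This proves i).

We have $|\cL_{e_i}g|^2=\sum_{j,k}c_{ijk}^2(x_j-x_k)^2/(x_jx_k)$. By \eqref{triple}, a term is at most $C\kappa a$ if $i$ is the first index of its triple, and at most $\gamma c/a\le C\kappa b^2/a$ otherwise. This proves ii).

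The cubic $Q([X,Y],Z)$ on $\gg^3$ has gradient $([Y,Z],[Z,X],[X,Y])$ and vanishes at its critical points. So the {\L}ojasiewicz inequality and i) give
\begin{equation}\label{cubic}
\gamma\le C(\kappa c)^{1+\theta}.
\end{equation}
According as one, two or three of its indices are at most $l$, a triple contributes to the sum in iii) the amount
\[
2w\big(a^2-(c-b)^2\big),\qquad 4wc(a+b-c),\qquad\text{or}\qquad 2w\big(4ab-(a+b-c)^2\big).
\]
The first two are non-positive if $c\ge2b$. It follows that the three amounts are at most $4\gamma x/c^2$, with $x=a,b,c$ respectively. By \eqref{cubic} this is at most $C\kappa(\kappa x)^\theta$, and $x\le x_l$. The terms involving $\gh$ are at most $C\kappa$ and vanish if $C\kappa x_i<1$. This proves iii).
\end{proof}

\subsection{A monotone quantity}
The next quantity is Perelman's entropy \cite{Per} at a constant potential, with a corrected volume term. Related functionals for torus-invariant metrics appear in \cite{Lott,KPS}. It is important here that no torus invariance is needed.

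\begin{lemma}\label{mono}
Let $g_\tau$ be a locally homogeneous Ricci flow and let $V_1\subset V_2\subset T_oM$ be fixed subspaces. Give subquotients of $T_oM$ the induced metrics, and let $\Pi$ be the $g_\tau$-orthogonal projection onto $V_2\cap V_1^\perp$. Then
\[
W=\tau\scal+\tfrac12\log\frac{\det(\tau^{-1}g_{V_2/V_1})}{\det g_{V_1}\,\det g_{T_oM/V_2}}
\qquad\text{satisfies}\qquad W'=-2\big|\tau\Ric-\tfrac12\Pi\big|^2 .
\]
\end{lemma}

\begin{proof}
We have $(\tau\scal)'=\tau\scal-2\tau^2|\Ric|^2$. The second summand has derivative $\tau\langle\Ric,2\Pi-\mathrm{Id}\rangle-\frac12\Tr\Pi$.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{sec:A}

\subsection{The collapsing torus}
We apply Proposition \ref{alg} to $g_\tau$ with $\kappa=C/\tau$.

\begin{prop}\label{torus}
There is an $\Ad(\fH)$-invariant abelian subalgebra $\gt\subset\gm_0$ such that the quantity $W$ for $(V_1,V_2)=(\gt,\gm)$ is bounded and $\tau\Ric-\frac12\Pi\to0$. The metrics $h$ and $b$ induced on $\gt$ and on $\gm/\gt\simeq\gn$ satisfy
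\begin{equation}\label{rough}
\tau^{o(1)}Q\le g_\tau\le C\tau Q,\qquad h\le\tau^{o(1)}Q,\qquad b\ge\tau^{1+o(1)}Q .
\end{equation}
Every $Q$-unit vector of $\gt$ is within $Q$-distance $\tau^{-1/2+o(1)}$ of $\mathfrak e_\tau=\mathrm{span}(e_1,\dots,e_d)$, where $d=\dim\gt$.
\end{prop}

\begin{proof}
Put $y_i=x_i/\tau$ and $D_k=x_1\cdots x_k=\min_{\dim V=k}\det g_V$, with determinants taken relative to $Q$. The function $D_k$ is locally Lipschitz, and Proposition \ref{alg} iii) gives
\begin{equation}\label{Dk}
(\log D_k)'\le Cy_k^\theta\quad\text{almost everywhere.}
\end{equation}
Let $W_V$ be the quantity of Lemma \ref{mono} for $(V,\gm)$. Then
\[
W_k:=\max_{\dim V=k}W_V=\tau\scal+\tfrac12\log\frac{y_{k+1}\cdots y_m}{D_k}
\]
is non-increasing. Since $\tau\scal$ is bounded,
\begin{equation}\label{prod}
y_{k+1}\cdots y_m\le Ce^{2W_k}D_k\le CD_k .
\end{equation}

Suppose that $D_k$ is bounded above and $W_k\to-\infty$. Then $k<m$, and $y_{k+1}\to0$ by \eqref{prod}. By \eqref{Dk}, $D_{k+1}\le\tau^{o(1)}$. Using \eqref{prod} again,
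\[
y_{k+1}^{\,m-k+1}\le CD_k\,y_{k+1}=CD_{k+1}/\tau\le\tau^{-1+o(1)} .
\]
So $y_{k+1}^\theta$ is integrable in $s$, and $D_{k+1}$ is bounded above by \eqref{Dk}. Starting from $D_0=1$, we therefore reach an index $d$ such that $D_d$ is bounded above and $W_d$ is bounded below.

The sets $\{V:W_V(\tau)\ge\inf W_d\}$ in the Grassmannian of $d$-planes are non-empty, compact and nested. Choose $\gt$ in their intersection. Then $W_\gt$ is bounded, so $E=\tau\Ric-\frac12\Pi$ is square integrable in $s$. By \eqref{typeI}, $|E|^2$ is Lipschitz in $s$. Hence $E\to0$. The equations
\[
g'=g(\Pi\cdot,\Pi\cdot)+2E,\qquad h'=2E|_\gt,\qquad b'=b+2E(\Pi\cdot,\Pi\cdot)
\]
give all of \eqref{rough} except $g_\tau\le C\tau Q$.

The trace of $\tau\Ric$ on any $(d+1)$-plane is at least $\frac12-o(1)$. By Proposition \ref{alg} iii), $y_{d+1}$ is bounded away from zero. Then \eqref{prod} gives $y_m\le C$. The bounds $x_{d+1}\ge\tau/C$ and $h\le\tau^{o(1)}Q$ give the last assertion.

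Finally, $x_d\le\tau^{o(1)}$ and $\mathfrak e_\tau\to\gt$. So $\gt$ is an abelian subalgebra of $\gm_0$ by Proposition \ref{alg} i). It is $\Ad(\fH)$-invariant because $\gt=\{X:g_\tau(X,X)=O(\sqrt\tau)\}$.
\end{proof}

\subsection{Toral symmetry}
As in Brendle's work \cite{Br}, we evolve an almost Killing field by a heat equation. We constrain it to an adjoint orbit, which provides a Poincar\'e inequality with a very small constant.

\begin{prop}\label{sym}
We have $\cL_{X_0}g(t)=0$ for all $X_0\in\gt$ and all $t$.
\end{prop}

\begin{proof}
By density we may assume that $X_0$ and $\gt$ have the same centralizer in $\gm_0$. Let $\cO$ be the adjoint orbit of $X_0$ in the compact Lie algebra $\gm_0$. It is compact, and $\cO\cap\gt$ is finite. For $X\in\cO$, the maps $\ad X|_\gm$ are semisimple and mutually conjugate. So there is one real polynomial $p$, with $p(0)=1$, such that $p(\cL_X)\cL_X=0$ on invariant symmetric $2$-tensors for all $X\in\cO$. Put
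\[
S=\cL_Xg,\qquad Y=\dive S=\Delta X+\Ric(X),\qquad Z=p(\cL_X)Y,
\]
where divergences are regarded as vector fields. Then $Y-Z\in[X,\gm_0]=T_X\cO$.

\smallskip
\emph{Step 1. If $X\in\cO$ and $|S|+|\nabla X|$ is small enough, then}
\begin{equation}\label{poinc}
|S|\le C|X||\nabla S|,\qquad |Z|\le C|S||\nabla S| .
\end{equation}
Indeed, $|\ad X|_g^2=\frac12|S|^2-\Tr\big((\ad X_0|_\gm)^2\big)$ is bounded. So $\cL_X$ is a bounded operator on invariant tensors of a given type. From $p(\cL_X)S=0$ we get
\[
|S|\le C|\cL_XS|\le C|X||\nabla S|+C|\nabla X||S|,
\]
which gives the first inequality. Next, $[\cL_X,\nabla]R=\nabla S*R$ and $[\cL_X,\dive]R=S*\nabla R+\nabla S*R$ for any $2$-tensor $R$. By induction on $j$,
\[
|\nabla\cL_X^jS|\le C_j|\nabla S|,\qquad |\cL_X^j\dive S-\dive\cL_X^jS|\le C_j|S||\nabla S| .
\]
Since $p(\cL_X)S=0$, the second inequality follows.

\smallskip
\emph{Step 2. For large $\tau$ there is $X\in\cO$ with}
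\begin{equation}\label{init}
|X-X_0|_Q+|\cL_Xg_\tau|\le\tau^{-1/2+o(1)},\qquad |X|_{g_\tau}\le\tau^{o(1)} .
\end{equation}
Let $X_1$ be the $Q$-orthogonal projection of $X_0$ to $\mathfrak e_\tau\subset\gm_0$. Write $X_0-X_1=U+[V,X_0]$ with $U,V\in\gm_0$, $[U,\gt]=0$ and $|U|_Q+|V|_Q\le\tau^{-1/2+o(1)}$. Then
\[
X:=e^{-\ad V}X_0=X_1+U+R,\qquad |R|_Q\le\tau^{-1+o(1)} .
\]
Each summand contributes at most $\tau^{-1/2+o(1)}$ to $|\cL_Xg_\tau|$. For $X_1$ this is Proposition \ref{alg} ii). For $R$ it follows from $x_m/x_1\le\tau^{1+o(1)}$. For $U$, note that $\ad U$ kills $\gt$, so its $g_\tau$-norm is at most $\tau^{o(1)}|U|_Q$ by \eqref{rough}. The bound on $|X|_{g_\tau}$ also follows from \eqref{rough}.

\smallskip
\emph{Step 3.} Starting from this $X$ at time $-\tau$, solve $\partial_tX=Y-Z$ on $\cO$ up to time $-\tau/2$. The identity $\Delta_LS=\cL_Yg-2\cL_X\Ric$ for the Lichnerowicz Laplacian gives $\partial_tS=\Delta_LS-\cL_Zg$. Hence
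\begin{equation}\label{energy}
\partial_t|S|^2\le-2|\nabla S|^2+C|t|^{-1}|S|^2+4\langle Y,Z\rangle .
\end{equation}
As long as $|S|\le\tau^{-1/4}$ and $|X|\le\tau^{1/4}$, formula \eqref{bochner} shows that Step 1 applies. For large $\tau$ we obtain
\[
\partial_t|S|^2\le-|\nabla S|^2\le-c\,\tau^{-1/2}|S|^2,\qquad c>0 .
\]
Thus $|S|$ does not increase, and $\int|\partial_tX|\,dt\le C\sqrt\tau\,(\int|\nabla S|^2dt)^{1/2}\le\tau^{o(1)}$. The metrics on $[-\tau,-\tau/2]$ are uniformly equivalent, so $|X|\le\tau^{o(1)}$. Both assumptions therefore persist on the whole interval.

By \eqref{rough}, the path $X(t)$ stays within $Q$-distance $o(1)$ of $\gt$, hence of the finite set $\cO\cap\gt$. It starts near $X_0$. So, as $\tau\to\infty$,
\[
X(-\tau/2)\to X_0,\qquad |S(-\tau/2)|^2\le e^{-c\sqrt\tau/2}.
\]

Now continue with the linear equation $\partial_tX=Y$ on $\gm_0$ up to time $-1$. Then \eqref{energy} holds without its last term, so $|S(-1)|^2+\int|\nabla S|^2dt\le\tau^Ce^{-c\sqrt\tau/2}$. With \eqref{rough}, this also gives $|X(-1)-X(-\tau/2)|_Q\to0$. Letting $\tau\to\infty$, we find $\cL_{X_0}g(-1)=0$. Uniqueness for ordinary differential equations gives the claim at all times.
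\end{proof}

\subsection{Convergence}
\begin{proof}[Proof of Theorem \ref{A}]
Proposition \ref{sym} gives a), so \eqref{KK} holds. We first estimate $u=|A|_b^2$, using $Q$ on the values of $A$. Since $h(AX,AX)\le g(X,X)$ for $X\in\gn$, \eqref{rough} gives $u\le\tau^{o(1)}$. Moreover $2\Ric_N(b)\ge\partial_\tau b=(1+o(1))b/\tau$, so $|dA|_b^2\ge(1-o(1))u/\tau$ by \eqref{bochner}. For large $\tau$,
\[
\partial_\tau u=2|dA|_b^2+2\langle F_0,dA\rangle_b-(1+o(1))\frac u\tau\ge\frac u{2\tau}-4|F_0|_b^2\ge\frac u{2\tau}-\tau^{-2+o(1)} .
\]
Integrating $\partial_\tau(\tau^{-1/2}u)$ from $\tau$ to $\infty$ yields $u\le\tau^{-1+o(1)}$. Thus $|A|_Q+|F|_Q\le\tau^{o(1)}$.

It follows that $|\partial_\tau h|_h\le\tau^{-2+o(1)}$, so $h$ converges to an inner product $h_\infty$. Since $W_\gt$ is bounded and $\beta\le CQ$, the metrics $\beta$ stay in a compact set. By \eqref{KKs}, $\beta'=-\nabla\Phi+O(\rho)$ with $\rho=e^{-s/2}$. Put $z=(\beta,\rho)$ and $\Psi(z)=\Phi(\beta)+\Lambda\rho^2$. For a large constant $\Lambda$,
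\[
-\Psi'\ge C^{-1}(|\nabla\Phi|+\rho)^2\ge C^{-2}|\nabla\Psi||z'| .
\]
So $\Psi$ decreases strictly to a limit $\Psi_\infty$, which is its value on the compact limit set of $z$. The {\L}ojasiewicz inequality gives $|z'|\le-C\big((\Psi-\Psi_\infty)^\alpha\big)'$ for large $s$. Hence $\beta$ converges, and its limit $\bar g$ is a critical point of $\Phi$. That is, $\Ric_N(\bar g)=\frac12\bar g$. By Lemma \ref{conn}, $A\to\bar A$. This proves b) and $g_\tau/\tau\to0\oplus\bar g$. The limit determines the pair.

By continuity $g_\tau$ is $\Ad(\overline\fK)$-invariant. So $(M,g_\tau/\tau)\to\fG/\overline\fK$ is a Riemannian submersion, and the base metrics converge to the quotient of $\bar g$. Given $\varepsilon>0$, the exponential of some bounded subset of $\gt$ is $\varepsilon$-dense in the fiber $\overline\fK/\fH$ with respect to $Q$. As $g_\tau/\tau\le CQ$ and $h/\tau\to0$, the diameter of the fibers tends to zero. This proves the Gromov--Hausdorff convergence. If $\gt=0$, the convergence is smooth. If $\gt\ne0$, the volume of $g_\tau/\tau$ tends to zero with bounded curvature, and so does the injectivity radius.
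\end{proof}

The following consequence is needed for Theorem \ref{C}.

\begin{corollary}\label{closed}
Along an ancient homogeneous Ricci flow on a compact manifold, every closed invariant $1$-form $\eta$ is parallel.
\end{corollary}

\begin{proof}
This is clear on a torus. Otherwise, $\alpha=\eta-\eta|_\gt\circ\vartheta$ is an invariant $1$-form on $N$. It is bounded in $s$ and solves $\alpha'=\delta_\beta d\alpha$ by \eqref{KKs}. By Lemma \ref{conn} it vanishes. So $\eta$ is closed and dual to a Killing field in $\gt$.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{sec:B}

A sequence converges in $\cA_M(\gt,\bar g)$ if the triples $(h,A,\beta)$ converge uniformly on some half-line $s\ge s_0$. Convergence in $\cA_N(\bar g)$ is defined in the same way using $\beta$ alone. Continuity is understood in terms of sequences. The argument below is of Hartman--Grobman type.

\begin{proof}[Proof of Theorem \ref{B}]
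Given $h_\infty$, put $z=(h-h_\infty,A-\bar A,\beta-\bar g)$. Then \eqref{KKs} takes the form
\begin{equation}\label{pert}
z'=V(z)+e^{-s}P(z,h_\infty),\qquad V(0)=0,
\end{equation}
where $V$ and $P$ are smooth for $z$ in a neighborhood of $0$ independent of $h_\infty$. By the proof of Theorem \ref{A}, the elements of $\cA_M(\gt,\bar g)$ with limit $h_\infty$ correspond to the germs at $s=+\infty$ of solutions to \eqref{pert} that tend to $0$. By Lemma \ref{conn} and its integral formula, the germs of solutions to $z'=V(z)$ that tend to $0$ form a space homeomorphic to $\cA_N(\bar g)$. We match these two sets.

Let $L=dV|_0$, and choose $\varepsilon\in(0,1)$ such that no eigenvalue of $L$ has real part $-\varepsilon$. Let $\mathcal B$ be the Banach space of continuous curves $w$ on $\bR$ with $\sup e^{\varepsilon s}|w(s)|<\infty$. For $v\in\mathcal B$, the equation $w'=Lw+v$ has a unique solution $w=\cG v$ in $\mathcal B$, and $\cG$ is bounded. Put
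\[
f(z)=\chi(z)\big(V(z)-Lz\big),\qquad k(s,z)=\psi(s-s_0)\,e^{-s}\chi(z)P(z,h_\infty).
\]
Here $\chi$ is a cut-off function equal to $1$ near $0$, and $\psi$ is one that vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Choose $\chi$ with small support, and then $s_0\geq0$ large and continuous in $h_\infty$, so that $f$ and $k$ have Lipschitz constants at most $1/(4\|\cG\|)$ in $z$. Our germs extend uniquely to solutions on $\bR$ of
\[
z'=Lz+f(z)+k(s,z)\qquad\text{and}\qquad z_0'=Lz_0+f(z_0),
\]
respectively. If one of $z,z_0$ solves its equation and $w=z-z_0\in\mathcal B$, then the other does exactly when
\[
w=\cG\big(f(z)-f(z_0)+k(\cdot,z)\big).
\]
Whichever of $z,z_0$ is given, the right side is a contraction in $w\in\mathcal B$. So the condition $z-z_0\in\mathcal B$ defines a bijection between the two sets of solutions, and it preserves convergence to $0$.

The norm of $w$ is bounded locally uniformly in $h_\infty$. If the given solutions and the parameters $h_\infty$ converge, then the curves $w$ converge locally uniformly, by the Arzel\`a--Ascoli theorem and uniqueness. By their uniform decay they converge uniformly on half-lines. This proves continuity in both directions.

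It remains to describe $\cA_N(\bar g)$, the set of germs of solutions to $\beta'=-\nabla\Phi$ that converge to $\bar g$. Write $\beta=e^r\beta_1$ with $\det\beta_1=\det\bar g$. Then
\[
\Phi=2e^{-r}\scal_N(\beta_1)+r\dim\gn+\text{const},
\]
so the Hessian of $\Phi$ at $\bar g$ has $q+1$ positive eigenvalues. The local stable manifold therefore has dimension $q+1$. Cutting off the non-linear terms on it identifies its germs of trajectories with $\bR^{q+1}$. If $\bar g$ is non-degenerate, then $\Phi$ is Morse--Bott at $\bar g$. In that case every trajectory converging to $\bar g$ does so exponentially, and so lies in the stable manifold.
\end{proof}

\begin{prop}\label{iso}
If $\gt$ is maximal abelian in $\gm_0$, then each $g\in\cA_M(\gt,\bar g)$ is isometric to at most countably many elements of $\cA_M(\gt,\bar g)$.
\end{prop}

\begin{proof}
Let $\mathsf I$ be the isometry group of the flow $g$. An isometry $\phi$ from $g$ to another element gives a homomorphism $a\mapsto\phi^{-1}a\phi$ from $\fG$ to $\mathsf I$. Homomorphisms between two compact Lie groups fall into countably many conjugacy classes. If $\phi_1$ and $\phi_2$ give conjugate ones, then $\phi_2\psi\phi_1^{-1}$ commutes with $\fG$ for some $\psi\in\mathsf I$. It is therefore the right translation by some $n$ normalizing $\fH$, and $\Ad(n)$ preserves $\gt$ by Theorem \ref{A}. Such $n$ form a compact group. By maximality its identity component lies in $\fK$, so it acts trivially by Theorem \ref{A} a). Each conjugacy class thus accounts for finitely many solutions.
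\end{proof}

\section{Proof of Theorem \ref{C}}\label{sec:C}

\subsection{The Lie algebra of Killing fields}
Consider an ancient Ricci flow satisfying \eqref{typeI}, possibly defined only near a point $o$, with a transitive Lie algebra $\gg$ of Killing fields. Let $\gh$ be the isotropy algebra and $B$ the Killing form, which is negative definite on $\gh$. The Ricci tensor of a metric inherits its Killing fields. So, by uniqueness for ordinary differential equations, the full algebra of Killing fields does not depend on time. On $\gg$ we use the norms
\[
\|Y\|_\tau^2=\tau^{-1}|Y|_{g_\tau}^2(o)+|\nabla Y|_{g_\tau}^2(o).
\]

\begin{lemma}\label{adj}
For each $\tau\ge1$ there is an inner product $\sigma_\tau$ on $\gg$, equivalent to $\|\cdot\|_\tau^2$ uniformly in $\tau$, for which the symmetric part of $\ad X$ has norm at most $C\tau^{-1/2}|X|_{g_1}(o)$ for all $X\in\gg$. In particular,
\begin{equation}\label{adbound}
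|\ad X|_{\sigma_\tau}^2\le-B(X,X)+C\tau^{-1}|X|_{g_1}^2(o).
\end{equation}
\end{lemma}

\begin{proof}
Let the base point vary in the definition of $\|\cdot\|_\tau^2$. This gives an equivariant map $\sigma$ to the symmetric space of inner products on $\gg$. Since $\nabla^2Y=\Rm*Y$, we have $|d\sigma|^2\le C/\tau$.

Evolve $\sigma$ from time $-\tau$ by the harmonic map heat flow along $g(t)$. By equivariance this is an ordinary differential equation for the $\gh$-invariant inner product $\sigma(o)$. In the Bochner formula the Ricci term cancels against the evolution of the metric, and the target is non-positively curved. Hence $\partial_t|d\sigma|^2\le-2|\nabla d\sigma|^2$, and so $\int|\partial_t\sigma|^2dt\le C/\tau$. The flow therefore exists up to time $-1$ and moves $\sigma(o)$ a bounded distance.

Let $\sigma_\tau$ be its final value. At that time $|d\sigma|^2\le C/\tau$, and $d\sigma(X)$ is twice the symmetric part of $\ad X$.
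\end{proof}

Letting $\tau\to\infty$, we see that all $\ad X$ have imaginary eigenvalues. So $\gg$ is unimodular and $B\le0$. Put
\[
\gu=\ker B,\qquad \ga=[\gg,\gu],\qquad V_1=(\gh+\ga)/\gh,\qquad V_2=(\gh+[\gg,\gg])/\gh .
\]
Then $\gu$ is a nilpotent ideal with $\gu\cap\gh=0$, and $-B$ is an invariant inner product on $\gg/\gu$. By \eqref{adbound}, for fixed $Y\in\gg$ and $X\in\gu$ the operator norms satisfy
\begin{equation}\label{op}
\|\ad Y\|_\tau\le C,\qquad \|\ad X\|_\tau\le C\tau^{-1/2}.
\end{equation}
The annihilator of $V_2\subset T_oM$ consists of the closed invariant $1$-forms $\eta$. By \eqref{bochner},
\begin{equation}\label{eta}
\partial_\tau|\eta|^2=-2\Ric(\eta,\eta)=2|\nabla\eta|^2 .
\end{equation}
So the metric induced on $T_oM/V_2$ is non-increasing in $\tau$.

\subsection{Blow-down limits}
Now let $(M,g(t))$ be an ancient homogeneous flow and $\fG$ the identity component of its isometry group. Given $\tau_j\to\infty$, pull back the flows $\tau_j^{-1}g(\tau_jt)$ to a fixed small ball $U\subset\bR^m$ by their exponential maps at $o$ and time $-1$. By \eqref{typeI}, a subsequence converges smoothly to a Ricci flow on $U\times(-\infty,0)$ satisfying \eqref{typeI}. We call it a \emph{blow-down limit}. The next lemma shows in particular that it is locally homogeneous.

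\begin{lemma}\label{limit}
Let $\pi$ be a homomorphism of $\fG$ onto a compact group $\fL\subset\mathsf O(r)$. After passing to a subsequence, there is a Lie algebra $\hat\gg$ of pairs $(Y,A)$, with $Y$ a Killing field of the limit flow and $A\in\gl$, that projects onto $T_0U$ and onto $\gl$. Every uniform limit $\omega$ of $\pi$-equivariant $\bR^r$-valued forms is smooth and satisfies $\cL_Y\omega+A\omega=0$ for $(Y,A)\in\hat\gg$.
\end{lemma}

\begin{proof}
Fix a small $\varepsilon>0$. If $a\in\fG$ maps $o$ to $\exp x$ with $|x|\le\varepsilon$, then $a$ lifts to an isometry $\tilde a$ of the pulled-back flow, defined on a ball of uniform radius, with $\tilde a(0)=x$. The sets of pairs $(d\tilde a_0,\pi(a))$ subconverge in the Hausdorff sense to a compact set $\Gamma$. Its elements are local isometries of the limit paired with elements of $\fL$, and $\omega$ is equivariant under them.

The set $\Gamma$ is closed under the locally defined products and inverses. Near the identity it is thus a closed local subgroup of a Lie group; let $\hat\gg$ be its Lie algebra. Finitely many translates of a neighborhood of the identity cover $\Gamma$. By Sard's theorem, it suffices to show that the projections of $\Gamma$ to $U$ and to $\fL$ have positive measure. The first contains the $\varepsilon$-ball.

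For the second, choose a compact $\Omega\subset\fG$ with $\pi(\Omega)=\fL$. By \eqref{typeI} and Hamilton's distance estimate \cite[Section 17]{Ham}, $d_{g_\tau}\le d_{g_1}+C\sqrt\tau$. So $\Omega\cdot o$ has bounded diameter for $g_{\tau_j}/\tau_j$. By volume comparison it is covered by a bounded number of balls of radius $\varepsilon/2$. Hence a bounded number of translates of $\pi\{a:d(o,ao)\le\varepsilon\}$ cover $\fL$, and this passes to the limit.
\end{proof}

Let $c(s)$ be the sequence $(\nabla^k\Rm)_{k\ge0}$ of $g_\tau/\tau$ in an orthonormal frame, modulo $\mathsf O(m)$. By \eqref{typeI}, $c$ is a uniformly continuous curve in a compact metrizable space $\mathcal J$. Let $\cP\subset\mathcal J$ be the closed subset on which $\nabla\Ric=0$, $2\Ric$ is a projection, and $\Rm$ vanishes on $\ker\Ric$. A locally homogeneous space in $\cP$ is locally a product $\bR^d\times N$ with $\Ric_N=\frac12g_N$.

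\begin{prop}\label{rec}
If the curve $\hat c$ of a blow-down limit satisfies $\hat c(s_j)\to\hat c(0)$ for some $s_j\to\infty$, then $\hat c(0)\in\cP$.
\end{prop}

\begin{proof}
In this proof $g_\tau$ denotes the limit flow, $\gg$ its full algebra of Killing fields, and $\tau_j=e^{s_j}$. By Nomizu's theorem \cite{No}, the map $Y\mapsto(Y,\nabla Y)(o)$ identifies $\gg$ with a subspace of $\bR^m\oplus\mathfrak{so}(m)$. This subspace is cut out by linear equations with coefficients $\nabla^k\Rm$, and its bracket is expressed through $\Rm$.

The subspaces for $g_{\tau_j}/\tau_j$ and for $g_1$ have the same dimension. So in suitable frames the former converge to the latter, together with brackets and isotropy algebras. All these pairs of Lie algebras are isomorphic, and orbits of real algebraic groups are locally closed. Hence the isomorphisms can be chosen to converge to the identity. This gives $\phi_j\in\mathrm{Aut}(\gg,\gh)$ with
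\begin{equation}\label{auto}
\|\phi_j\,\cdot\,\|_{\tau_j}\to\|\cdot\|_1,\qquad \tau_j^{-1}\phi_j^*g_{\tau_j\tau}\to g_\tau .
\end{equation}
The second limit holds first for $\tau=1$, and then locally uniformly in $\tau$ by continuous dependence.

We claim that the quantity $W$ for $V_1\subset V_2$ is bounded below along $\tau_j$. The metric on $T_oM/V_2$ is bounded above by \eqref{eta}. The space $V_2/V_1$ is an equivariant quotient of $\Lambda^2(\gg/\gu)$, on which $\phi_j$ acts orthogonally. So $\det(\tau_j^{-1}g_{V_2/V_1})$ has a positive limit by \eqref{auto}. Finally, the bracket factors through $\ad\gg\times\ad\gg$. So $\|[Y,X]\|_\tau\le C\|\ad Y\|_\tau\|\ad X\|_\tau$ holds for $\tau=1$, and by \eqref{auto} uniformly for $\tau=\tau_j$. With \eqref{op} we obtain
\begin{equation}\label{slow}
\|Z\|_{\tau_j}\le C\tau_j^{-1/2}\|Z\|_1\qquad(Z\in\ga).
\end{equation}
Thus the metric on $V_1$ is bounded above along $\tau_j$, and the claim follows.

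By Lemma \ref{mono}, $\tau\Ric-\frac12\Pi$ is square integrable on $s\geq0$. Since $\phi_j$ preserves $V_1$ and $V_2$, \eqref{auto} shows that it vanishes identically. So $\ker\Ric=V_1\oplus V_2^\perp$. By \eqref{eta}, the closed invariant $1$-forms are parallel.

Moreover, $g_\tau|_{V_1}$ is constant. By \eqref{slow} and Lemma \ref{adj}, $\tau_j\sigma_{\tau_j}|_\ga$ subconverges to a $\gg$-invariant inner product. For an orthonormal basis $(Z_i)$ of $\ga$, the function $\sum|Z_i|^2$ is constant. Hence $\sum|\nabla Z_i|^2=\sum\Ric(Z_i,Z_i)=0$. So $\ker\Ric$ is spanned by parallel fields.
\end{proof}

\begin{corollary}\label{dens}
For each neighborhood of $\cP$, the set of $s\ge0$ for which $c(s)$ lies in it has density one. Consequently, for $Y\in\gg$ and $Z\in\ga$,
\begin{equation}\label{subpol}
\tau^{o(1)}g_1\le g_\tau\le\tau^{1+o(1)}g_1,\qquad \|Y\|_\tau\le\tau^{o(1)},\qquad \|Z\|_\tau\le\tau^{-1/2+o(1)},
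\end{equation}
and $[\gu,\ga]=0$.
\end{corollary}

\begin{proof}
Extend $c$ by a constant to $s<0$. The shifts $c(s+\cdot)$ are precompact in $C(\bR,\mathcal J)$. Any limit of their empirical measures over $0\le s\le S$, as $S\to\infty$, is shift invariant and is carried by curves of blow-down limits. By Poincar\'e recurrence and Proposition \ref{rec}, almost every such curve has $\hat c(0)\in\cP$. This proves the density statement.

On $\cP$ we have $0\le2\Ric\le1$, so integrating $g'=2\tau\Ric$ gives the first estimate. The endomorphism $\nabla Y$ satisfies $\partial_\tau\nabla Y=\nabla\Ric*Y$ and $|\nabla Y|^2=-\Tr\big((\nabla Y)^2\big)$. So $\partial_\tau|\nabla Y|\le C\tau^{-3/2}|Y|$, which gives the second estimate. The third follows from \eqref{op}. Applying \eqref{op} once more, elements of $[\gu,\ga]$ have $g_1$-length at most $\tau^{-1/2+o(1)}$ at $o$. They therefore lie in $\gh\cap\gu=0$.
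\end{proof}

\subsection{The splitting theorem}

\begin{prop}\label{par}
If $\gb\subset\ga$ is a minimal non-zero ideal of $\gg$ and is not central, then $\gb$ consists of parallel fields.
\end{prop}

\begin{proof}
The compact algebra $\gg/\gu$ acts irreducibly on $\gb$, with imaginary eigenvalues. So the image $\fL$ of $\fG$ in $\mathsf{GL}(\gb)$ is compact, and $\gl$ annihilates no non-zero vector. Take a basis $(Z_i)$ that is orthonormal for an invariant inner product. Then $\omega=(dZ_i^\flat)$ is a closed equivariant $2$-form.

Killing fields satisfy $\partial_\tau Z^\flat=2\Ric(Z)=\delta dZ^\flat$. So $\omega$ solves the linear ordinary differential equation $\partial_\tau\omega=d\delta\omega$. Suppose that $\omega\neq0$. With $\Ric$ acting on forms as a derivation,
\[
\lambda(s):=(\log|\omega|^2)'=2\tau\,\frac{|\delta\omega|^2-\langle\Ric\cdot\,\omega,\omega\rangle}{|\omega|^2}\ge-C .
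\]
We show that $\liminf\lambda(s_j)\ge0$ whenever $s_j\to\infty$ and $c(s_j)$ approaches $\cP$. By Corollary \ref{dens} this gives $|\omega|^2\ge\tau^{o(1)}$, contradicting \eqref{subpol}.

We may assume that $\lambda(s_j)\le0$. Rescale the metric by $e^{-s_j}$ and normalize $\omega$ to unit length. Then $|\delta\omega|$ is bounded, and so is $|\nabla\omega|$ by the Weitzenb\"ock formula. A subsequence converges, uniformly and weakly in $W^{1,2}$, to a closed unit form on a ball in $\bR^d\times N$. We again call it $\omega$. It is equivariant under the algebra $\hat\gg$ of Lemma \ref{limit}. Write $\omega=\omega_0+\omega_1+\omega_2$ according to the degree along $N$. By lower semicontinuity, it suffices to prove
\begin{equation}\label{gap}
|\delta\omega|^2\ge\tfrac12|\omega_1|^2+|\omega_2|^2 .
\end{equation}

By Lemma \ref{adj} for the product flow, integration by parts is valid for $\hat\gg$-equivariant forms. They form a finite-dimensional double complex with differentials $d_\bR$ and $d_N$. The Hodge Laplacian $\Delta_\bR+\Delta_N$ preserves the bidegree, and both summands are non-negative. By the Weitzenb\"ock formula it is at least $\frac12$ on forms of bidegree $(1,1)$. By \eqref{bochner} along $N$, we have $\Delta_N\ge1$ on $\delta_N$-closed forms of bidegree $(0,1)$, and hence on $d_N$-exact forms of bidegree $(0,2)$. So \eqref{gap} holds if the $\Delta_N$-harmonic part $\xi$ of $\omega_2$ vanishes.

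Since $d_\bR\omega_2=-d_N\omega_1$, the form $d_\bR\xi$ is both $\Delta_N$-harmonic and $d_N$-exact. So it vanishes, and $\xi$ is pulled back from $N$. For the flow $|t|g_N$, the norms $\|\cdot\|_\tau$ do not depend on $\tau$. Lemma \ref{adj} therefore provides an invariant inner product on the algebra $\mathfrak{kill}(N)$ of Killing fields of $N$.

Let $(Y_k,A_k)$ be a basis of the image of $\hat\gg$ in $\mathfrak{kill}(N)\oplus\gl$, orthonormal for an invariant inner product. Then $\sum A_k\iota_{Y_k}\xi$ is equivariant, with differential $-\sum A_k^2\xi$. Pairing with the harmonic form $\xi$ gives $A_k\xi=0$ for all $k$. The $A_k$ span $\gl$, so $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
First suppose that $M$ is simply connected and has no non-zero parallel vector field. We show that $M$ is compact.

As a module over the reductive algebra $\gg/\gu$, the ideal $\ga$ is the sum of a submodule on which the action is nilpotent and one without trivial subquotients. The second vanishes by Proposition \ref{par}. So $\gg$ acts nilpotently on $\ga$, and hence on $\gu$. It follows that $\gh$ and any Levi factor $\gs$ commute with $\gu$. It also follows that the radical acts nilpotently on $\gg$, so it equals $\gu$. Thus $\gg=\gs\oplus\gu$, with $\gs$ compact and $\gu$ nilpotent of step at most two. Moreover $\gh+[\gg,\gg]\subset\gs+\mathfrak z$, where $\mathfrak z$ is the center.

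Identify $T_oM$ with the $B$-orthogonal complement $\gm\supset\gu$ of $\gh$. The centralizer $\gm_0$ of $\gh$ in $\gm$ is a subalgebra, and up to sign its bracket is that of invariant vector fields. For $X\in\gu$, let $X_\tau\in\gm_0$ be the $g_\tau$-orthogonal projection of $X$ to $V_2^\perp$, viewed as an invariant field. By \eqref{eta} and \eqref{typeI},
\[
|X_\tau|\le C,\qquad |\nabla X_\tau|\le C\tau^{-1/2}.
\]
For $X,Y\in\gu$ we get $|[X_\tau,Y_\tau]|_{g_\tau}\le C\tau^{-1/2}$. So $[X_\tau,Y_\tau]\to0$ in $\gm$ by \eqref{subpol}. But $X_\tau-X$ and $Y_\tau-Y$ lie in $\gs+\mathfrak z$, so the $\gu$-component of this bracket is $[X,Y]$. Hence $\gu$ is abelian.

Therefore $\fG=\fG_c\times\bR^l$, where $\fG_c$ is compact and contains the isotropy group. If $l>0$, Corollary \ref{closed} applied to $M/\mathbb Z^l$ yields a non-zero parallel field. So $l=0$ and $M$ is compact.

In general, the Euclidean de Rham factor of the universal cover is independent of time, by uniqueness for ordinary differential equations. So the universal cover is $M_c\times\bR^k$ with $M_c$ compact. Deck transformations commute with a transitive group of isometries. They therefore have constant displacement, and act on $\bR^k$ by translations. Let $V$ be the span of these translations. Then $M$ is the product of a compact quotient of $M_c\times V$ with $V^\perp$. The transitive group preserves this splitting, so the compact factor is homogeneous.
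\end{proof}

\section{Proof of Corollary \ref{D}}\label{sec:D}

We use the Einstein metrics of Wang and Ziller \cite{WZ} on circle bundles over $S^2\times S^2$, with an irrational slope. Let $(\epsilon_i)$ and $(\tilde\epsilon_i)$ be dual to bases of the two copies of $\mathfrak{su}(2)$ in which $[E_1,E_2]=E_3$ cyclically. For $0<\varphi<\frac\pi2$ put
\[
x=\frac2{1+\cos^2\varphi},\qquad y=\frac2{1+\sin^2\varphi},\qquad \eta=x\cos\varphi\,\epsilon_3+y\sin\varphi\,\tilde\epsilon_3 ,
\]
\[
\bar g=\eta^2+x(\epsilon_1^2+\epsilon_2^2)+y(\tilde\epsilon_1^2+\tilde\epsilon_2^2).
\]
The kernel $\gt$ of $\bar g$ is a line in $\mathrm{span}(E_3,\tilde E_3)$. The space $N$ fibers locally over the product of two spheres of curvatures $1/x$ and $1/y$, with parallel curvature form $d\eta$. Its Ricci eigenvalues are
\[
\tfrac12(\cos^2\varphi+\sin^2\varphi),\qquad \tfrac1x-\tfrac12\cos^2\varphi,\qquad \tfrac1y-\tfrac12\sin^2\varphi .
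\]
All three equal $\frac12$, so $(\gt,\bar g)$ is an Einstein pair. By Theorem \ref{B} it is the limit of an ancient solution.

The ratio $y\sin\varphi/(x\cos\varphi)$ takes every positive value. Choose $\varphi$ so that it is irrational. Then $\overline\fT$ is the maximal torus, and $x\ne y$. By Theorem \ref{A} c), the Gromov--Hausdorff limit is a product of two round spheres of different curvatures. This proves Corollary \ref{D}.

\smallskip
Every local blow-down limit of these solutions has Ricci tensor of rank five. It is therefore not the product of the four-dimensional Gromov--Hausdorff limit with a flat factor. So the description of local limits in \cite[Theorem B ii)]{KP}, in the version available to us, has to be modified to allow non-closed tori.

\end{document}
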